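\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\NK}{\mathrm{NK}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bG}{\mathbf G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\ld}{\langle}
\newcommand{\rd}{\rangle}

\begin{document}

\title[The Bass--Quillen conjecture for torsors]{The Bass--Quillen conjecture for torsors in large residue characteristic}
\author{Claude}
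\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Bass--Quillen conjecture for torsors under totally isotropic reductive groups over all regular rings of a given dimension, ramified or not, outside a finite set of residue characteristics. The proof rests on a theorem for arbitrary Noetherian rings: after inverting an integer that depends only on the Chevalley group $G$, a locally trivial $G$-torsor over $R[T]$ is trivial as soon as its fibre at $0$ and its fundamental vector bundles are trivial. We also obtain a relative version of Vorst's theorem over ramified regular local rings. As an application, we extend Gubeladze's theorem to principal bundles in characteristic zero.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The study of classical groups over $R[T]$, for a regular ring $R$, rests on two homotopy invariance theorems. When $R$ is essentially of finite type over a field, Lindel \cite{Lin} showed that projective $R[T]$-modules are extended, and Vorst \cite{Vor} showed that $\SL_n(R[T])=\SL_n(R)\E_n(R[T])$ for $n\ge3$. Vorst's theorem and its symplectic analogue drive the improved injective stability bounds for smooth algebras. Most recently, Banerjee--Chakraborty \cite{BC} obtained such bounds for relative groups from a relative form of the theorem.

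The expected general statement is the \emph{Bass--Quillen conjecture for torsors} \cite[\S3.6]{Ces}: if $\bG$ is a totally isotropic reductive group scheme over a regular ring $R$, then every Zariski locally trivial $\bG$-torsor over $R[T_1,\dots,T_n]$ is extended from $R$. Here \emph{totally isotropic} means that, over each local ring of $R$, every simple factor of the adjoint group contains $\Gm$. Lindel's method presents $R$ as an \'etale neighbourhood in an affine space. No such presentation is available for a general ramified regular local ring, that is, one of mixed characteristic $(0,p)$ with $p\in\mathfrak m^2$. In this article we use a different method, which is insensitive to ramification. Our main theorem is the following (see Section~\ref{BQ}).

\begin{theorem}\label{main}
For every $d$ there is an integer $N_d\ge1$ with the following property. Let $R$ be a regular ring of dimension at most $d$ in which $N_d$ is invertible, and let $\bG$ be a totally isotropic reductive $R$-group scheme. Then, for every $n$, every Zariski locally trivial $\bG$-torsor over $R[T_1,\dots,T_n]$ is extended from $R$.
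\end{theorem}

The conjecture was proved for rings containing a field by Stavrova \cite{St19}, after work of Asok--Hoyois--Wendt \cite{AHW}. Guo--Liu \cite{GL} treated smooth algebras over a valuation ring over which the group is defined. The model for Theorem~\ref{main} is Rao's theorem \cite{Rao} on vector bundles, where $d=3$ and $6$ is invertible; for that dimension see also Li \cite{Li}. Our concern is with general groups, and type $A$ is included because the proof passes through it. We do not compute $N_d$, and we make no claim at the primes that divide it.

\subsection{Detecting torsors over arbitrary rings}
By a \emph{Chevalley group} we mean a split simply connected semisimple group scheme over $\Z$. We call a homomorphism $\iota:G\to H$ of Chevalley groups \emph{generating} if it induces a surjection of complex representation rings. The stabilization map $\Sp_{2n}\to\Sp_{2n+2}$ is an example. If $V_1,\dots,V_r$ are the fundamental Weyl modules of $G$ and $e\ge0$, then so is
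\[
\iota_e:G\longrightarrow\prod_{j=1}^r\SL(V_j\oplus\Z^e).
\]
The next result assumes neither regularity nor a bound on the dimension. We write $\E_G$ for the elementary subgroup of $G$.

\begin{theorem}\label{detect}
Let $\iota:G\to H$ be generating, where $G$ is simple of rank at least $2$. There is an integer $m(\iota)\ge1$ such that the following hold for every Noetherian ring $R$ in which $m(\iota)$ is invertible.
\begin{enumerate}
\item Let $\cE$ be a $G$-torsor over $R[T]$ which is trivial at $T=0$. Assume that $\cE$ is Zariski locally trivial, or that $\Q\subset R$. If the $H$-torsor $\iota_*\cE$ is trivial, then $\cE$ is trivial.
\item Let $I\subset R$ be any ideal, and let $\alpha\in G(R[T],I[T])$ with $\alpha(0)=1$. If $\iota(\alpha)\in\E_H(R[T],I[T])$, then $\alpha\in\E_G(R[T],I[T])$.
\end{enumerate}
\end{theorem}

For $\iota=\iota_0$, part (1) reduces the conjecture for $G$ to the case of projective modules, in all dimensions at once, outside a finite set of primes depending only on $G$. For $\Sp_{2n}\to\Sp_{2n+2}$, part (2) is an injective stability theorem for arbitrary ideals that starts at $2n=4$.

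The key point is that $c\mapsto\alpha(c)$ is a \emph{polynomial map} modulo elementary matrices. We prove this by substituting rational functions into a high finite difference of $\alpha$. The functions are chosen so that the terms cancel in pairs at every pole, and Horrocks' theorem then kills the difference. A second use of the same substitution excludes torsion among the matrices that patch a torsor. It then suffices to compare $G$ and $H$ up to torsion, which we do by rational $\A^1$-homotopy theory.

\subsection{A relative version of Vorst's theorem for ramified rings}
In large residue characteristic we extend \cite[Theorem 1.2]{BC} from regular spots over a field to all regular local rings, and to all types. The absolute case is known for unramified rings \cite{St14,St20}.

\begin{theorem}\label{vorst}
Let $G$ be a simple Chevalley group of rank at least $2$. Let $R$ be a regular local ring of dimension at most $d$ in which $m(\iota_{d+3})$ is invertible. If $I=R$, or if $R/I$ is regular, then
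\[
G(R[T],I[T])=\E_G(R[T],I[T]).
\]
\end{theorem}

\subsection{Application: principal bundles on affine toric varieties}
Gubeladze \cite{Gub} proved Anderson's conjecture that projective modules over seminormal affine monoid algebras over a field are free. In Section~\ref{toric} we deduce the corresponding statement for torsors.

\begin{theorem}\label{gub}
Let $k$ be a field of characteristic zero, $M$ a seminormal affine monoid without nontrivial units, and $\bG$ a totally isotropic reductive $k$-group. Every $\bG$-torsor over $k[M]$ which is trivial at the vertex is trivial.
\end{theorem}

\subsection{Layout of the article}
Section~\ref{prelim} collects known results. Section~\ref{div} proves the polynomiality statement, and Section~\ref{patch} applies the same idea to patching matrices. Section~\ref{retr} constructs a retraction of $H$ onto $G$ up to a power. Theorems~\ref{detect} and~\ref{vorst} are proved in Section~\ref{det}, the main theorem in Section~\ref{BQ}, and the application in Section~\ref{toric}.

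\subsection{Convention}
Rings are commutative and Noetherian, and projective modules are finitely generated. Unless stated otherwise, $G$ is a simple Chevalley group of rank at least $2$. We write $R\ld T\rd$ for the localization of $R[T]$ at the monic polynomials; it has the same dimension as $R$ \cite[IV.1]{Lam}. If $x$ is a matrix or a torsor over $R[T]$ and $a$ lies in an $R$-algebra, then $x(a)$ is its base change along $T\mapsto a$.

\section{Preliminaries}\label{prelim}

\subsection{Elementary subgroups}
The group $\E(S)=\E_G(S)$ is generated by the root subgroups, and it is normal in $G(S)$ \cite{Tad}. We put
\[
\K(S)=G(S)/\E(S),\qquad \NK(S)=\ker\big(\K(S[T])\xrightarrow{T=0}\K(S)\big).
\]
For an ideal $J$, let $G(S,J)$ be the congruence subgroup, and let $\E(S,J)$ be the normal closure in $\E(S)$ of the root elements with parameter in $J$.

\begin{lemma}\label{E}
Let $S$ be a ring.
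\begin{enumerate}
\item If $S$ is semilocal, then $\K(S)=1$. If $J$ lies in the Jacobson radical, then $G(S,J)\subset\E(S)$. If $(S,J)$ is a henselian pair, then $\K(S)\cong\K(S/J)$.
\item An element of $\NK(S)$ which is trivial in every $\NK(S_{\mathfrak m})$ is trivial.
\item The map $\K(S[T])\to\K(S\ld T\rd)$ is injective.
\item If $S\to S'$ is surjective modulo $s\in S$, then $\E(S'_s)$ is the product of the images of $\E(S_s)$ and $\E(S')$.
\item If $b\in S$, then the kernels of $\K(S)\to\K(S_b)$ and $\K(S)\to\K(S/b)$ commute. If $\dim S<\infty$, then $\K(S)$ is nilpotent.
\item If $S$ is a regular $\Q$-algebra, then $\NK(S)=1$.
\item If $S\to S/J$ has a section, then $\E(S)\cap G(S,J)=\E(S,J)$.
\end{enumerate}
\end{lemma}

Part (1) is standard, by the Gauss decomposition and the smoothness of $G$. Parts (2), (3), (4) and (6) are the local-global principle, monic inversion, Vorst's lemma and Vorst's theorem for Chevalley groups \cite{Abe,St14,St20}. Part (5) is due to Hazrat--Vavilov \cite{HV}, following Bak \cite{Bak}. For (7), split the parameter of each generator by means of the section.

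The next lemma is the commutativity principle of Rao--Sharma \cite{RS}.

\begin{lemma}\label{central}
If $\alpha\in\NK(R)$ and $a$ lies in an $R$-algebra $S$, then $\alpha(a)$ is central in $\K(S)$.
\end{lemma}
\begin{proof}
For $\beta\in\K(S)$, the commutator $[\alpha(aX),\beta]$ belongs to $\NK(S)$. It is locally trivial by Lemma~\ref{E}(1), hence trivial by Lemma~\ref{E}(2). Put $X=1$.
\end{proof}

\subsection{Torsors}

\begin{lemma}\label{T}
Let $\bG$ be a reductive group scheme over a ring $S$.
\begin{enumerate}
\item A torsor over $S[T]$ which is extended over every $S_{\mathfrak m}[T]$ is extended.
\item Let $\bG$ be totally isotropic. A torsor over $\mathbb P^1_S$ which is trivial along $\infty$ is trivial over $\A^1_S$. In particular, a torsor over $S[T]$ which is trivial over $S\ld T\rd$ is trivial.
\item Let $S\to S'$ be flat and an isomorphism modulo $s$. Then torsors over $S$ are equivalent to pairs of torsors over $S_s$ and $S'$ together with an isomorphism over $S'_s$.
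\item If $(S,J)$ is henselian, then a torsor which is trivial over $S/J$ is trivial.
\item Let $S$ be a field and $\bG$ split. A generically trivial torsor over $S[T]$ is trivial. In characteristic zero, every torsor over $S[T]$ is extended.
\end{enumerate}
\end{lemma}

Part (1) is Quillen patching \cite[\S5.1]{Ces}. Part (2) is the Horrocks theorem of \v Cesnavi\v cius--Fedorov \cite{CF}, part (3) is proved in \cite{MB}, and (4) holds because torsors are smooth and affine. In (5), a generically trivial torsor reduces to a Borel subgroup and is therefore trivial. The last assertion follows from Steinberg's theorem and \cite{RR}.

We also need a continuity property near infinity.

\begin{lemma}\label{cont}
Let $\cE$ be a $G$-torsor over $R[T]$, and let $\alpha\in G(R[T])$. There is $w\ge1$ such that, for every $R$-algebra $S$ and all $a\in t^{-1}S[[t]]$, $b\in t^wS[[t]]$, we have
\[
\cE(a+b)\cong\cE(a)\text{ over }S((t)),\qquad \alpha(a+b)=\alpha(a)\text{ in }\K(S((t))).
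\]
\end{lemma}
\begin{proof}
Embed $G$ in some $\SL_n$. The entries of $\alpha(T+X)\alpha(T)^{-1}-1$ are polynomials divisible by $X$. For large $w$ they take values in $tS[[t]]$, and Lemma~\ref{E}(1) gives the second assertion.

The scheme $\operatorname{Isom}(\cE(T),\cE(T+X))$ is smooth and affine over $R[T,X]$, and has a section along $X=0$. By \cite[Tags 07M7, 00U9]{SP}, it has a point in an \'etale algebra
\[
B=R[T,X][y_1,\dots,y_n]/(F_1,\dots,F_n)\quad\text{with}\quad B/XB=R[T].
\]
Translate $y$ and multiply $F$ by an invertible matrix over $R[T]$, so that each monomial of $F-y$ is divisible by $X$ or has degree at least $2$ in $y$. Let $\nu$ bound the degrees in $T$, and take $w\ge2\nu+2$. Then $t^{-\nu-1}F(a,b,t^{\nu+1}y)$ has coefficients in $S[[t]]$ and is congruent to $y$ modulo $t$. By Hensel's lemma it has a zero. This gives a map $B\to S((t))$ with $(T,X)\mapsto(a,b)$.
\end{proof}

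\subsection{Polynomial maps}
For a tuple $c=(c_1,\dots,c_k)$ and $J\subset\{1,\dots,k\}$, put $c_J=\sum_{j\in J}c_j$. Let $\varphi:V\to N$ be a map between abelian groups with $\varphi(0)=0$. We call it \emph{polynomial} if, for some $k$,
\[
\sum_J(-1)^{|J|}\varphi(c_J)=0\quad\text{for all }c\in V^k.
\]
Equivalently, its linear extension kills $\mathfrak a^k$, where $\mathfrak a$ is the augmentation ideal of the group ring $\Z[V]$. Hence sums of polynomial maps are polynomial.

\begin{lemma}\label{poly}
If $V$ is a $\Z[1/m]$-module and $\varphi$ is polynomial, then the subgroup generated by $\varphi(V)$ is $m$-divisible. In particular, if one power of $m$ kills all values of $\varphi$, then $\varphi=0$.
\end{lemma}
\begin{proof}
The subgroup is a quotient of $\mathfrak a/\mathfrak a^k$, and $\mathfrak a^j/\mathfrak a^{j+1}$ is a quotient of $V^{\otimes j}$.
\end{proof}

\section{Divisibility of unstable $\mathrm{NK}_1$-groups}\label{div}

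We begin with a lemma on removable poles. Modifying a torsor along an auxiliary divisor of $\mathbb P^1$ is a technique familiar from Fedorov--Panin \cite{FP}. In this section, an \emph{object} over an $R$-algebra is either a torsor under a fixed totally isotropic reductive $R$-group, or an element of $\K$ of that algebra.

\begin{lemma}\label{pole}
Let $\cF$ be an object over $R[A_1,\dots,A_k]$ with $\cF(0)$ trivial, and let $S$ be an $R$-algebra. Let $f\in S[z]$ have invertible leading coefficient and $f(0)=1$. Let $p=(p_1,\dots,p_k)$ be polynomials of degree less than $\deg f$, and let $B$ be the $f$-adic completion of $S[z]$. If $\cF(p/f)$ is trivial over $B_f$, then $\cF(p(0))$ is trivial over $S$.
\end{lemma}
\begin{proof}
The functions $p_j/f$ are regular on $\mathbb P^1_S\setminus V(f)$ and vanish along $\infty$. In the case of torsors, Lemma~\ref{T}(3) extends $\cF(p/f)$ to $\mathbb P^1_S$. The extension is trivial along $\infty$, hence over $\A^1_S$. Restrict it to $z=0$.

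In the other case, represent $\cF$ by a matrix $\Delta$ with $\Delta(0)=1$. By Lemma~\ref{E}(4) we can write $\Delta(p/f)=\varepsilon\Delta'$, where $\varepsilon\in\E(S[z]_f)$ and $\Delta'\in G(S[z]_f)\cap G(B)=G(S[z])$. Put $t=1/z$. The matrix $\Delta(p/f)$ is congruent to $1$ modulo $t$ over $S[t]_{1+tS[t]}$, so it is elementary there. Hence $\Delta'$ is elementary over $S\ld z\rd$, and therefore over $S[z]$. Put $z=0$.
\end{proof}

\begin{proposition}\label{crit}
Let $w\ge1$, $k=w+2$ and $S=R\ld T\rd$. Call $a\in S((t))^k$ \emph{degenerate} if all its coordinates lie in $t^{-1}S[[t]]$ and at least one lies in $t^wS[[t]]$. Let $\cF$ be an object over $R[A_1,\dots,A_k]$ with $\cF(0)$ trivial. If $\cF(a)$ is trivial for every degenerate $a$, then $\cF(c)$ is trivial for every $c\in S^k$.
\end{proposition}
\begin{proof}
The elements $T,T^2,\dots,T^k$ and their pairwise differences are units of $S$. Put
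\[
t_j=1-T^jz,\qquad f=t_1\cdots t_k,\qquad p_j=c_j\,t_j^{\,w+1}.
\]
The $t_j$ are pairwise comaximal, so $B_f=\prod_lS((t_l))$. In the $l$-th factor every $p_j/f$ has at most a simple pole, while $p_l/f$ is divisible by $t_l^w$. Thus $p/f$ is degenerate in each factor. Since $p(0)=c$, Lemma~\ref{pole} concludes the proof.
\end{proof}

The following is an unstable form of Weibel's theorem \cite{Wei} on $\mathrm{NK}_*$. For a related result on rows of length $\dim R+1$, see \cite{Sha}.

\begin{theorem}\label{NK}
For $\alpha\in\NK(R)$, the map $c\mapsto\alpha(c)$ from $R[T]$ to the centre of $\K(R[T])$ is polynomial. If $m$ is invertible in $R$, then the abelian group $\NK(R)$ is uniquely $m$-divisible.
\end{theorem}
\begin{proof}
Take $w$ from Lemma~\ref{cont}, and let $k=w+2$. Put $\cF=\prod_J\alpha(A_J)^{(-1)^{|J|}}$; the factors are central by Lemma~\ref{central}. Let $a$ be degenerate, with $a_j\in t^wS[[t]]$. For each $J\not\ni j$, the factors of $\cF(a)$ indexed by $J$ and $J\cup\{j\}$ cancel. Proposition~\ref{crit} and Lemma~\ref{E}(3) now give $\cF(c)=1$ in $\K(R[T])$ for all $c\in R[T]^k$.

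Apply Lemma~\ref{poly} with $V=RT$. It shows that $\alpha$ lies in an $m$-divisible subgroup of $\NK(R)$. If $\alpha^m=1$, then every $\alpha(c)^m=1$, and the same lemma gives $\alpha=1$.
\end{proof}

We end with a lemma which lets us enlarge the base ring.

\begin{lemma}\label{desc}
Let $R$ be local and $R'\ne0$ a finite \'etale $R$-algebra. Let $\cF$ be an object over $R[T]$ with $\cF(0)$ trivial. If $\cF$ is trivial over $R'[T]$, then it is trivial.
\end{lemma}
\begin{proof}
Suppose first that $R'$ is generated by a unit. Then $R'=R[z]/(f)$ with $f$ as in Lemma~\ref{pole}. Since $R'$ is \'etale, the $f$-adic completion of $R[z]$ is an $R'$-algebra. So that lemma applies with $S=R[T]$, $k=1$ and $p_1=T$.

Such a generator exists if the residue field is large compared with the degree of $R'$. Otherwise, let $R_1=R[z]/(f_1)$, where $f_1$ is a monic lift of an irreducible polynomial of large degree over the finite residue field. Apply the first case to $R_1\to R_1\otimes_RR'$, and then to $R\to R_1$.
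\end{proof}

\section{Absence of torsion among patching matrices}\label{patch}

Fix $s\in R$. For an $R$-algebra $S$, let $S^h$ be its henselization along $sS$, and put $C(S)=S^h[1/s]$. These rings are Noetherian and ind-\'etale over $S$. They are functorial in $S$, and their formation commutes with quotients.

A matrix $\gamma\in G(C(S))$ patches the trivial torsors over $S_s$ and $S^h$ to a torsor $\cE_\gamma$ over $S$, compatibly with base change. We have
\begin{equation}\label{coset}
\cE_\gamma\cong\cE_{\gamma'}\iff\gamma'\in G(S_s)\,\gamma\,G(S^h).
\end{equation}
By Lemma~\ref{E}(4), the torsor $\cE_\gamma$ is trivial if and only if the class of $\gamma$ lies in $\K(S_s)\K(S^h)$, where we mean the images in $\K(C(S))$.

Let $Z(S)$ be the set of \emph{central} elements of $\K(C(S))$ that lie in $\K(S_s)\K(S^h)$. This is a subgroup. Indeed, if $xy$ and $x'y'$ are central, then $(xy)(x'y')=(xx')(y'y)$ and $(xy)^{-1}=x^{-1}y^{-1}$.

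For $\gamma$ over $C(R[T])$ and $a\in S$, functoriality defines $\gamma(a)$ over $C(S)$.

\begin{theorem}\label{tors}
Let $R$ have finite dimension, and let $m$ be invertible in $R$. Then the kernel of $\K(C(R[T]))\xrightarrow{T=0}\K(C(R))$ has no $m$-torsion.
\end{theorem}
\begin{proof}
We use induction on $d=\dim R$, starting with the zero ring. Let $\gamma\in G(C(R[T]))$ satisfy $\gamma(0)=1$, and let $\gamma^m$ be elementary. We show that $\gamma$ is elementary.

\smallskip\noindent\textbf{Step 1.} \emph{If $S$ is an $R$-algebra of dimension at most $d$ and $a\in S$, then $\gamma(a)$ is central in $\K(C(S))$.}

Let $\beta\in\K(C(S))$, and let $\Sigma$ be the set of elements of $S$ that lie in no minimal prime. The ring $\Sigma^{-1}C(S)$ is Noetherian and ind-\'etale over an Artinian ring, so it is Artinian. Hence $\beta$ is trivial over $C(S)_b$ for some $b\in\Sigma$. Since $\dim S/b<d$, the induction hypothesis shows that $\gamma$ is elementary over $C((S/b)[T])$. Thus $\gamma(a)$ is elementary over $C(S)/b$, and it commutes with $\beta$ by Lemma~\ref{E}(5).

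\smallskip\noindent\textbf{Step 2.} \emph{The torsor $\cE_\gamma$ is trivial.}

Take $w$ from Lemma~\ref{cont} for $\cE_\gamma$, and let $k=w+2$. Put
\[
\Delta=\prod_J\gamma(A_J)^{(-1)^{|J|}}\in G(C(R[A_1,\dots,A_k])),
\]
with the factors in any fixed order. Let $S=R\ld T\rd$ and $L=S((t))$. Both have dimension at most $d$, since $t$ lies in the Jacobson radical of $S[[t]]$. So Step 1 applies to both.

Let $a\in L^k$ be degenerate, with $a_j\in t^wS[[t]]$. For $J\not\ni j$ we have $\cE_{\gamma(a_J+a_j)}\cong\cE_{\gamma(a_J)}$. By \eqref{coset} and centrality,
\[
\gamma(a_J+a_j)\,\gamma(a_J)^{-1}\in Z(L).
\]
Therefore $\Delta(a)\in Z(L)$, and $\cE_\Delta(a)$ is trivial. Proposition~\ref{crit}, applied to the torsor $\cE_\Delta$, gives $\Delta(c)\in Z(S)$ for every $c\in S^k$.

This says that $c\mapsto\gamma(c)$ is a polynomial map from $S$ to the centre of $\K(C(S))$ modulo $Z(S)$. Its values are killed by $m$, so it is trivial by Lemma~\ref{poly}. Taking $c=T$, we see that $\cE_\gamma$ is trivial over $R\ld T\rd$. Lemma~\ref{T}(2) shows that it is trivial over $R[T]$.

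\smallskip\noindent\textbf{Step 3.}
We can now write $\gamma=\alpha h$ with $\alpha\in G(R_s[T])$ and $h\in G(R[T]^h)$. Replacing these by $\alpha\alpha(0)^{-1}$ and $h(0)^{-1}h$, we may assume $\alpha(0)=h(0)=1$. As $\K(R[T]^h)=\K((R/s)[T])$, their classes lie in $\NK(R_s)$ and $\NK(R/s)$.

The images of these two abelian groups generate an abelian subgroup of $\K(C(R[T]))$, because the first is central by Lemma~\ref{central}. By Theorem~\ref{NK}, the map $c\mapsto\gamma(c)=\alpha(c)h(c)$ from $RT$ to this subgroup is polynomial. Its values are killed by $m$, so Lemma~\ref{poly} gives $\gamma=1$ in $\K(C(R[T]))$.
\end{proof}

\section{Retractions up to a power}\label{retr}

In this section $k=\overline\Q$. Let $\mathcal D$ be the derived $\infty$-category of Nisnevich sheaves of $\Q$-vector spaces on smooth $k$-schemes, and let $L$ be its $\A^1$-localization. The functor $L$ is monoidal and preserves colimits. A complex is $\A^1$-local if and only if its homology sheaves are strictly $\A^1$-invariant \cite[Chapter 6]{Mor}. For a pointed space $X$, let $\widetilde\Q[X]$ be its reduced chain complex, and put $M(X)=L\widetilde\Q[X]$.

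The functor which adds transfers, from $L\mathcal D$ to $\mathrm{DM}^{\rm eff}(k,\Q)$, has a colimit-preserving right adjoint. Let $\cT\subset L\mathcal D$ consist of the objects on which the unit of this adjunction is an equivalence. It is closed under shifts, retracts and colimits. We use the following known results.
\begin{enumerate}
\item[(a)] For $j\ge2$, the fundamental class $\A^j\setminus0\to K(\Z(j),2j-1)$ is an isomorphism on $\A^1$-homotopy sheaves tensored with $\Q$. This holds over any field that is not formally real \cite[\S5]{AFH}.
\item[(b)] The motive of $G_k$ in $\mathrm{DM}^{\rm eff}(k,\Q)$ is a finite sum of objects $\Q(a)[b]$ \cite{Big}.
\item[(c)] The Quillen $K$-theory of the variety $G_k$ is generated, as a $K_*(k)$-algebra, by the classes in $K_1$ of the fundamental representations \cite{Lev}.
\item[(d)] For a smooth $k$-algebra $B$, we have $[\Spec B,G]_{\A^1}=\K(B)$. This combines \cite[\S4.3]{AHW} with Lemma~\ref{E}(6).
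\end{enumerate}

\begin{lemma}\label{tate}
We have $M(G)\in\cT$.
\end{lemma}
\begin{proof}
We first treat $X=\A^j\setminus0$ for $j\ge2$. Put $N=\Q(j)[2j-1]$; its homology lies in positive degrees. The diagonals give a map $\widetilde\Q[\Omega^\infty N]\to\prod_{i\ge1}\Sym^iN=\bigoplus_{i\ge1}\Sym^iN$. It is an equivalence on stalks, by the rational homology of Eilenberg--Mac Lane spaces. By (a), we get
\[
M(X)\simeq\bigoplus_{i\ge1}L\Sym^iN .
\]
In particular $N$ is a retract of $M(X)$. The transposition on $M(X)[1]^{\otimes2}=M(\A^{2j}/(\A^{2j}\setminus0))$ is induced by a linear map, whose determinant is a square in $k$. It is therefore the identity \cite[Chapter 3]{Mor}. So the transposition on $M(X)^{\otimes2}$ is $-1$, and $L\Sym^iM(X)=0$ for $i\ge2$. The same then holds for the retract $N$. Thus the unit $M(X)\to N$ is an equivalence.

Let $\cT_c$ be the thick subcategory generated by the $M(\Gm)^{\otimes j}$ with $j\ge c$. Since $M(X)=M(\Gm)^{\otimes j}[j-1]$, we have shown that $\cT_2\subset\cT$. It remains to see that $M(G)\in\cT_2$.

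Every Bruhat cell of $G$ is a product of a torus and an affine space. Its normal bundle is trivial, being pulled back from a Schubert cell. By homotopy purity, removing a cell of codimension $c$ changes $M(-_+)$ by an object of $\cT_c$. Let $U\subset G$ be the union of the big cell $\Omega$ and the cells $D_1,\dots,D_r$ of codimension one. Let $U'\subset\A^r$ be the union of $\Gm^r$ and the coordinate strata $D'_1,\dots,D'_r$ of codimension one. Then $U\to G$ and $U'\to\A^r$ induce equivalences modulo $\cT_2$.

The highest weight matrix coefficients of the fundamental representations define a morphism $\delta:G\to\A^r$. It restricts to a trivial affine space bundle $\Omega\to\Gm^r$, and the divisor of $\delta_j$ is the closure of $D_j$. Hence $\delta$ induces a map between the purity triangles of $U$ and $U'$. This map is an equivalence on the open parts. On the closed parts its cone is
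\[
\bigoplus_j\operatorname{cone}\big(M(D_{j+})\to M(D'_{j+})\big)\otimes M(\Gm)[1],
\]
which lies in $\cT_2$. Thus $M(G_+)\to M(\A^r_+)=\Q$ is an equivalence modulo $\cT_2$.
\end{proof}

\begin{proposition}\label{rho0}
If $\iota:G\to H$ is generating, then there are a morphism of varieties $\rho:H_k\to G_k$ and an integer $q\ge1$ such that $\rho\iota$ and $g\mapsto g^q$ have the same class in $\K(k[G])$.
\end{proposition}
\begin{proof}
Let $\cG$ be the motivic localization of $G_k$. It is a connected group object, and its homotopy sheaves are strictly $\A^1$-invariant \cite{Mor}. Let $\cG_\Q$ be the telescope of the power maps with exponents $2,3,4,\dots$. On stalks, $\cG\to\cG_\Q$ is rationalization.

Let $\Psi$ be the endomorphism of $\widetilde\Q[\cG]$ induced by squaring. By the Milnor--Moore theorem, the rational homology of a stalk of $\cG$ is the enveloping algebra of its rational homotopy. On symmetrized products of $i$ primitive elements, $\Psi$ acts by $2^i$. Let $\mathfrak g$ be the telescope of $\widetilde\Q[\cG]$ that inverts $\Psi-2^i$ for all $i\ge2$. By the Poincar\'e--Birkhoff--Witt theorem, the Hurewicz map gives $\pi_*(\cG)\otimes\Q\cong H_*(\mathfrak g)$.

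This has two consequences. First, $\cG\to\Omega^\infty\mathfrak g$ factors through the rational homology equivalence $\cG\to\cG_\Q$ and gives $\cG_\Q\simeq\Omega^\infty\mathfrak g$. Second, $\mathfrak g$ is $\A^1$-local, so it is a telescope of copies of $M(G)$. By Lemma~\ref{tate}, $\mathfrak g\in\cT$. Hence $X\mapsto[X,\cG_\Q]$ is represented by an object of $\mathrm{DM}^{\rm eff}(k,\Q)$.

Since $\iota$ is generating, (c) shows that $K_*(H_k)\to K_*(G_k)$ is onto. Taking Adams eigenspaces, restriction is onto in rational motivic cohomology. By (b), the motive of $G_k$ is then a retract, through $\iota$, of the motive of $H_k$. So the canonical map $G_k\to\cG_\Q$ extends to $H_k$. By (d),
\[
[\Spec B,\cG_\Q]=\varinjlim\big(\K(B)\xrightarrow{x^2}\K(B)\xrightarrow{x^3}\cdots\big)
\]
for smooth $B$. A representative of the extension at a sufficiently late stage is the required $\rho$.
\end{proof}

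\begin{proposition}\label{rho}
Let $\iota:G\to H$ be generating. There are positive integers $q\mid m$, a finite \'etale $\Z[1/m]$-algebra $\Lambda\neq0$, and a morphism $\rho:H_\Lambda\to G_\Lambda$ with $\rho(1)=1$, such that the following hold in $\K(S)$ for every $\Lambda$-algebra $S$.
\begin{enumerate}
\item $\rho(\iota g)=g^q$ for $g\in G(S)$.
\item $\rho(h\varepsilon)=\rho(h)$ for $h\in H(S)$ and $\varepsilon\in\E_H(S)$.
\item $\rho(\alpha(1)h)=\rho(\alpha(1))\rho(h)$ for $h\in H(S)$ and $\alpha\in H(S[X])$ with $\alpha(0)=1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $\rho$ from Proposition~\ref{rho0}. As $G(k)=\E(k)$, we may assume $\rho(1)=1$. Let $h$ be the universal point of $H_k$ and $x$ a root subgroup of $H$. By Lemma~\ref{E}(6), $\rho(h\,x(X))\rho(h)^{-1}$ is elementary over $k[H][X]$. These factorizations, the one for $\rho(\iota g)g^{-q}$, and $\rho$ itself involve finitely many algebraic numbers. They are therefore defined over $\Lambda=\mathcal O_F[1/m]$ for a number field $F$. We take $m$ divisible by $q$ and by the discriminant of $F$. This gives (1) and (2).

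For (3), consider $\rho(\alpha(X))^{-1}\rho(\alpha(X)h)\rho(h)^{-1}\in\NK(S)$. Over each $S_{\mathfrak m}$ the matrix $h$ is elementary, so this class is locally trivial by (2). Apply Lemma~\ref{E}(2) and put $X=1$.
\end{proof}

We define $m(\iota)$ to be this integer $m$.

\section{Detection of torsors and Vorst's theorem}\label{det}

\begin{proof}[Proof of Theorem~\ref{detect}(1)]
The hypotheses are preserved by base change in $R$. By Lemmas~\ref{T}(1) and~\ref{desc}, we may assume that $R$ is a $\Lambda$-algebra of finite dimension $d$. We use induction on $d$, and we may again assume that $R$ is local. If $d=0$, then $\cE$ is trivial modulo the nilpotent maximal ideal by Lemma~\ref{T}(5), and hence is trivial.

Let $d>0$. Choose $s$ in the maximal ideal and outside the minimal primes. Both $R_s$ and $R/s$ have dimension less than $d$. So $\cE$ is trivial over $R_s[T]$ and over $(R/s)[T]$, and by Lemma~\ref{T}(4) also over $R[T]^h$. Thus $\cE=\cE_\gamma$ for some $\gamma\in G(C)$, where $C=C(R[T])$. Since $\cE(0)$ is trivial, \eqref{coset} lets us assume $\gamma(0)=1$.

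As $\iota_*\cE$ is trivial, we have $\iota\gamma=\alpha h$ with $\alpha\in H(R_s[T])$ and $h\in H(R[T]^h)$. As before, we may assume $\alpha(0)=h(0)=1$. Apply Proposition~\ref{rho}(1), and then (3) with the path $\alpha(XT)$. We obtain
\[
\gamma^q=\rho(\alpha)\rho(h)\quad\text{in }\K(C).
\]
Here $\rho(\alpha)\in\NK(R_s)$ and $\rho(h)\in\NK(R/s)\subset\K(R[T]^h)$. By Theorem~\ref{NK} they have $q$-th roots $\alpha'$ and $h'$ in these groups. Since $\alpha'$ is central in $\K(C)$, we get $\gamma^q=(\alpha'h')^q$.

Both $\gamma$ and $\alpha'h'$ lie in the kernel of $\K(C)\to\K(C(R))$. This group is nilpotent by Lemma~\ref{E}(5), and has no $q$-torsion by Theorem~\ref{tors}. In such a group $q$-th roots are unique. Hence $\gamma=\alpha'h'$ in $\K(C)$, and $\cE_\gamma$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{detect}(2)]
Suppose first that $I=R$. By Lemmas~\ref{E}(2) and~\ref{desc} we may assume that $R$ is a $\Lambda$-algebra. Then $\alpha^q=\rho(\iota\alpha)=1$ in $\NK(R)$, so $\alpha$ is elementary by Theorem~\ref{NK}.

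In general we pass to the double ring $D=R\times_{R/I}R$, as in \cite{BC}. Put $\alpha_L=(1,\alpha)\in G(D[T])$. The generators of $\E_H(R[T],I[T])$ lift in the same way to elements of $\E_H(D[T])$. So $\iota(\alpha_L)$ is elementary, and by the first case so is $\alpha_L$. The first projection $D\to R$ is split, with kernel $0\times I$. Hence $\alpha_L\in\E(D[T],(0\times I)[T])$ by Lemma~\ref{E}(7). The second projection gives $\alpha\in\E(R[T],I[T])$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{vorst}]
The ring $D=R\times_{R/I}R$ is semilocal of dimension at most $d$. By the last part of the previous proof, it suffices to show that $\K(D[T])=1$. Since $\K(D)=1$, we must show that $\NK(D)=1$.

In stable $K$-theory we have $NK_1(D)=NK_1(R)\oplus NK_1(R,I)$ and an exact sequence
\[
NK_2(R/I)\to NK_1(R,I)\to NK_1(R).
\]
The outer terms vanish by regularity, so $NK_1(D)=0$. By the Bass--Vaserstein stability theorem \cite{Lam}, every $\beta\in\SL_n(D[T])$ with $\beta(0)=1$ is then elementary if $n\ge d+3$. Now apply Theorem~\ref{detect}(2) to $\iota_{d+3}$ and the ring $D$.
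\end{proof}

\section{The Bass--Quillen conjecture for torsors}\label{BQ}

Let $r_d=\max\{8,d+3\}$. Define $N_d$ to be twice the product of the integers $m(\iota_{d+3})$, taken over the simple Chevalley groups of rank between $2$ and $r_d$.

\begin{proposition}\label{split}
Let $R$ be a regular local ring of dimension at most $d$ with $N_d$ invertible, and let $\bG$ be a split reductive group. Then every Zariski locally trivial $\bG$-torsor $\cE$ over $A=R[T]$ is trivial.
\end{proposition}
\begin{proof}
Since $R$ is local, $\cE(0)$ is trivial. Projective $A$-modules are stably free by Grothendieck's theorem. Those of rank greater than $d+1$ are free by Bass' cancellation theorem \cite{Lam}, and $\operatorname{Pic}(A)=0$.

\smallskip\noindent\textbf{Step 1.} Let $\bG$ be a simple Chevalley group of rank between $2$ and $r_d$. The torsor $(\iota_{d+3})_*\cE$ consists of oriented projective modules of rank greater than $d+1$, so it is trivial. Theorem~\ref{detect}(1) shows that $\cE$ is trivial. This covers all exceptional groups. It also shows that all projective $A$-modules of rank at least $3$ are free.

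\smallskip\noindent\textbf{Step 2.} A projective $A$-module $P$ of rank $2$ carries a symplectic form. By Step 1 for $\Sp_4$, its sum with a hyperbolic plane is the standard symplectic space $A^4$. So $P\cong v^\perp/Av$ for a unimodular vector $v\in A^4$. The module $A^4/Av$ is free, and $\SL_4(A)=\E_4(A)$ by Theorem~\ref{vorst}. Hence $v$ lies in the elementary orbit of the first basis vector. By Vaserstein's lemma \cite[Lemma 5.5]{VS}, it lies in the symplectic orbit of that vector, and $P$ is free.

Thus all projective $A$-modules are free. By splitting off hyperbolic planes, all symplectic $A$-spaces are standard. This settles types $A$ and $C$.

\smallskip\noindent\textbf{Step 3.} Let $\bG$ be a spin group of rank greater than $r_d$, and let $Q$ be the quadratic space of $\cE$. Since $2$ is invertible, Karoubi's theorem gives $W(A)=W(R)$. As projective $A$-modules are free, $Q$ is stably isometric to the split space $Q(0)\otimes A$. The Witt index of the latter exceeds $\dim A$, so $Q\cong Q(0)\otimes A$ by Roy's cancellation theorem. For both results see \cite[Chapters VI, VII]{Knu}. Hence $\cE$ is induced from a $\mu_2$-torsor over $A$. Such a torsor is extended from $R$, so $\cE$ is extended from $\cE(0)$ and is trivial.

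\smallskip\noindent\textbf{Step 4.} The proposition now holds for all Chevalley groups. In general, let $\bG'$ be the simply connected cover of the derived group of $\bG$, and let $\mathbf T'\to\mathbf T$ be the corresponding split maximal tori. On the Zariski site of $\Spec A$ we have exact sequences
\[
1\to\mu\to\bG'\to\bG\to\mathcal Q\to1,\qquad 1\to\mu\to\mathbf T'\to\mathbf T\to\mathcal Q\to1 .
\]
The central subsheaf $\mu$ is constant because $A$ is a normal domain. Since $A$ is factorial, $\mu$, $\mathbf T'$ and $\mathbf T$ have no higher Zariski cohomology. Hence $H^1(\mathcal Q)=0$ and $H^2(\mu)=0$. So $\cE$ lifts to a Zariski locally trivial $\bG'$-torsor, which is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We use induction on $n$, for all $R$ and $\bG$ at once. By Quillen patching, which also holds in several variables \cite[\S5.1]{Ces}, we may assume that $R$ is local. We must show that the given torsor $\cE$ is trivial.

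Let $n=1$. Since $R$ is normal, $\bG$ splits over a finite \'etale cover $R'$ \cite[XXIV, 4.1.6]{SGA}. By Proposition~\ref{split} and Lemma~\ref{T}(1), $\cE$ is trivial over $R'[T]$. By Lemma~\ref{desc} it is trivial.

Let $n>1$. The ring $R\ld T_1\rd$ is regular of dimension at most $d$. By induction, over $R\ld T_1\rd[T_2,\dots,T_n]$ the torsor is extended from its restriction to $T_2=\dots=T_n=0$. That restriction is trivial by the case $n=1$. So $\cE$ becomes trivial after inverting a monic polynomial in $T_1$. Lemma~\ref{T}(2), over the base $R[T_2,\dots,T_n]$, completes the proof.
\end{proof}

\section{Application: principal bundles on affine toric varieties}\label{toric}

\begin{proof}[Proof of Theorem~\ref{gub}]
The ring $A=k[M]$ has an $\mathbb N$-grading with $A_0=k$. Consider the Swan--Weibel map $\theta:A\to A[T]$, which sends $a\in A_i$ to $aT^i$. For a torsor $\cE$ over $A$, the torsor $\theta^*\cE$ restricts to $\cE$ at $T=1$. At $T=0$ it is pulled back from the vertex.

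Suppose first that $k$ is algebraically closed. The group $\bG$ is the quotient of a product of a torus and simple Chevalley groups by a finite central subgroup $\mu$. Homotopy invariance of \'etale cohomology, applied to $\theta$, gives $H^2(A,\mu)=0$. So $\cE$ lifts to the product, and we may treat the factors separately. All projective $A$-modules are free \cite{Gub}, which settles the torus and $\SL_2$. For any other factor it shows that $(\iota_0)_*\cE$ is trivial. Then $\theta^*\cE$ is trivial by Theorem~\ref{detect}(1), and so is $\cE$.

For general $k$, it follows that $\theta^*\cE$ is trivial over $(A\otimes_kk')[T]$ for some finite extension $k'/k$. It is trivial at $T=0$ by hypothesis. By Lemmas~\ref{desc} and~\ref{T}(1) it is trivial over $A[T]$. Put $T=1$.
\end{proof}

\end{document}
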